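# Hecke finiteness for the homology of arithmetic groups over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an absolutely almost simple isotropic group over a global field of characteristic $p$. Let $\Sigma$ be a finite set of places, and $k$ the sum of the ranks of $G$ at these places. The integral homology of the $\Sigma$-arithmetic subgroups of $G$ is finitely generated in degrees less than $k$, but need not be from degree $k$ on. For congruence subgroups we show that it is a finitely generated Hecke module in every degree. In degree $i\ge k$, the Hecke operators at any $i-k+1$ unramified places suffice, and $p$ is not inverted. The second part draws consequences for the Hecke algebra and its eigenclasses. The third part shows, for split groups and empty $\Sigma$, that this number of places is optimal, and computes the dimension of the Hecke algebra modulo $p$.

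## Introduction

*Chapter 1.* Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ over a finite field $\mathbf F_q$ of characteristic $p$, and let $\mathbf A$ be its ring of adeles. Let $G$ be a connected, absolutely almost simple $F$-group of $F$-rank $r\ge1$. Fix a finite set $\Sigma$ of places, possibly empty, and a compact open subgroup $K$ of $G(\mathbf A^\Sigma)$. Put
$$k=\sum_{v\in\Sigma}\operatorname{rank}_{F_v}G .$$
Let $R$ be a commutative noetherian ring, and $M$ an $R[G(F)]$-module that is finitely generated over $R$. The main case is $M=R=\mathbf Z$. The homology of level $K$ is
$$H_i(K,M)=H_i\big(G(F),\mathbf Z[G(\mathbf A^\Sigma)/K]\otimes M\big)=\bigoplus_{g\in G(F)\backslash G(\mathbf A^\Sigma)/K}H_i\big(G(F)\cap gKg^{-1},M\big).$$
If $G$ is simply connected and $\Sigma\neq\emptyset$, this is the homology of the congruence subgroup $G(F)\cap K$. If $\Sigma=\emptyset$, the sum is infinite and the groups are finite. For split $G$ and principal level, they are then the automorphism groups of $G$-bundles on $X$ with level structure.

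A place $v\notin\Sigma$ is *good* if $K=K_v\times K^v$, where $K_v$ is the stabilizer of a special vertex of the building of $G(F_v)$. Almost all places are good. The integral Hecke ring $\mathcal H_v$ of $(G(F_v),K_v)$ is then commutative [Cartier, §4.2] and acts on $H_i(K,M)$. For a finite set $S$ of good places, put $\mathcal H_S=\bigotimes_{v\in S}\mathcal H_v$.

**Theorem 1.** *If $i<k+|S|$, then $H_i(K,M)$ is a finitely generated $R\otimes\mathcal H_S$-module. It is already finitely generated over the $R$-algebra generated by the $r|S|$ operators $T_{v,\alpha}$ of 1.4.*

For example, let $\Gamma$ be a principal congruence subgroup of $SL_m(\mathbf F_q[t])$. Then $H_{m-1}(\Gamma,\mathbf Z)$ is finitely generated over the Hecke ring of any one prime not dividing the level, $H_m(\Gamma,\mathbf Z)$ over that of any two such primes, and so on.

The proof deforms cycles out of the cusps. In a given direction at infinity, the buildings at $\Sigma$ provide $k$ degrees of acyclicity. Each place of $S$ provides one more, because a suitable Hecke operator has a single leading term in that direction, with coefficient $1$. These degrees add up under tensor products. The fundamental lemma 1.7 joins the deformations obtained in the various directions.

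*Chapter 2.* Let $\mathbf T_i(M)$ be the $R$-algebra of endomorphisms of $H_i(K,M)$ generated by the $\mathcal H_v$ for all good $v$.

**Theorem 2.** *(i) The $R$-algebra $\mathbf T_i(M)$ is finitely generated, and $H_i(K,M)$ is a finitely generated module over it.*

*(ii) Let $L$ be an algebraically closed field of any characteristic, and $H^i(K,L)$ the dual of $H_i(K,L)$. If $i<k+|S|$, the simultaneous eigenspaces of $\mathcal H_S$ in $H^i(K,L)$ have finite and bounded dimension.*

*(iii) The generalized Hecke eigenclasses in $H^i(K,L)$ separate the elements of $H_i(K,L)$.*

*Chapter 3.* Here $G$ is split, $\Sigma$ is empty, and $K$ is a principal congruence subgroup of nontrivial level. We construct Eisenstein cohomology classes in characteristic $p$ that depend on $i$ points of the curve. They give the converse of Theorem 1 and the size of the Hecke algebra.

**Theorem 3.** *In this case, $H_i(K,\mathbf Z)$ is finitely generated over $\mathcal H_S$ if and only if $|S|>i$.*

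**Theorem 4.** *In this case, the ring $\mathbf T_i(\mathbf Z)/p$ has Krull dimension $r+i$.*

We do not know whether the bound of Theorem 1 is always optimal when $\Sigma$ and $S$ are both nonempty.

Over a number field, arithmetic groups have finitely generated homology. Over a function field this remains true with rational coefficients [Harder 3], but fails with integral ones. A $\Sigma$-arithmetic group is of type $F_{k-1}$ by the rank theorem [Bux–Köhl–Witzel], which contains the case $S=\emptyset$ of Theorem 1. It is not of type $FP_k$ [Bux–Wortman 1], and it has a subgroup of finite index with infinite $H^k(\,\cdot\,,\mathbf F_p)$ [Wortman].

In another direction, Xue proved for split groups that the $\ell$-adic cohomology of stacks of shtukas, for $\ell\ne p$, is finitely generated over the Hecke algebra of one place [Xue 1, Xue 2]. Her result includes the compactly supported automorphic functions, which correspond to $\Sigma=\emptyset$ and $i=0$.

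These results leave open whether Hecke operators restore finiteness at $p$ in degrees $i\geq k$, and we know of no earlier general theorem there. By Theorem 3, one place does not suffice. Our proof uses the connectivity of horospheres [Bux–Wortman 2], a Euclidean height built from reduction theory as in [Bux–Köhl–Witzel], and the method of [Bieri–Renz] for passing from linear heights to a Euclidean one.

## Chapter 1. The finiteness theorem

Let $P_0$ be a minimal parabolic $F$-subgroup of $G$ and $A\subset P_0$ a maximal split torus. Let $\Delta$ be the set of simple roots, and put $\mathfrak a=X_*(A)\otimes\mathbf R$. For $\alpha\in\Delta$ we write:

- $P_\alpha\supset P_0$ for the maximal parabolic subgroup whose Levi factor has simple roots $\Delta-\{\alpha\}$;
- $U_\alpha$ for its unipotent radical, and $\varpi_\alpha$ for the character by which $P_\alpha$ acts on $\det\operatorname{Lie}U_\alpha$;
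- $\lambda_\alpha$ for a cocharacter of $A$ on which $\alpha$ is positive and the other simple roots vanish.

Fix a scalar product on $\mathfrak a$ that is invariant under the Weyl group. Since $\varpi_\alpha$ is a positive multiple of a fundamental weight, there are constants $\kappa_\alpha>0$ such that
$$\langle x,x'\rangle=\sum_{\alpha\in\Delta}\kappa_\alpha\,\alpha(x)\,\varpi_\alpha(x').\tag{1}$$
Let $\Xi$ be the compact set of linear forms of norm $1$ in the cone $\sum_\alpha\mathbf R_{\ge0}\varpi_\alpha$. Fix a finite set $S$ of good places, and put $n=k+|S|$.

### The height

**1.1 The space $\mathcal Y$.** Let $\mathcal B_v$ be the building of $G(F_v)$. It is thick, irreducible and locally finite. The product $\mathcal B=\prod_{v\in\Sigma}\mathcal B_v$ has dimension $k$. For $v\in S$, identify $Y_v=G(F_v)/K_v$ with the orbit of the vertex $o_v$ fixed by $K_v$. Write $K=K'\times\prod_{v\in S}K_v$, and put
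$$Y'=G(\mathbf A^{\Sigma\cup S})/K',\qquad \mathcal Y=\mathcal B\times\prod_{v\in S}Y_v\times Y'.$$
The group $G(\mathbf A)$ acts properly and cocompactly on $\mathcal Y$. In particular the stabilizers in $G(F)$ are finite.

Fix a compact open subgroup $\mathbf K$ of $G(\mathbf A)$ that is a product of special maximal compact subgroups. The Iwasawa decomposition defines $\nu_0:G(\mathbf A)\to\mathfrak a$ by
$$\varpi_\alpha(\nu_0(bx))=\log_q|\varpi_\alpha(b)|\qquad(b\in P_0(\mathbf A),\ x\in\mathbf K).$$
We define a map $\nu:\mathcal Y\to\mathfrak a$ as a sum of maps on the factors, each also written $\nu$.

On $Y'$, let $\nu(gK')$ be the average of $\nu_0$ over $gK'$.

For $v\in\Sigma\cup S$, choose a minimal parabolic $F_v$-subgroup $B_v\subset P_0$ and a maximal split torus $A_v\subset B_v$. If $v\in S$, choose $A_v$ so that its apartment contains $o_v$, and take $o_v$ as origin. Identify the apartment with $X_*(A_v)\otimes\mathbf R$, so that $a\in A_v(F_v)$ translates by $\chi\mapsto\log_q|\chi(a)|_v$. On $\mathcal B_v$, let $\nu$ be the retraction onto this apartment from the chamber at infinity of $B_v$, followed by the projection to $\mathfrak a$ that is dual to $X^*(P_0)\to X^*(A_v)$.

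For $\xi\in\Xi$, the function $\xi\circ\nu$ on $\mathcal B_v$ is a nonzero multiple of a Busemann function, and it increases towards its centre. The centre of $\varpi_\alpha\circ\nu$ is fixed by $P_\alpha(F_v)$. Therefore
$$\varpi_\alpha(\nu(by))=\varpi_\alpha(\nu(y))+\log_q|\varpi_\alpha(b)|\qquad(b\in P_\alpha(\mathbf A),\ y\in\mathcal Y).\tag{2}$$

The distance between two points of $\mathcal Y$ is the sum of their distances in the buildings if their components in $Y'$ agree, and is infinite otherwise. It is $G(F)$-invariant. We scale it so that $\nu$ is $1$-Lipschitz.

**1.2 Reduction theory.** Put
$$\mathfrak S(c)=\{y\in\mathcal Y:\ \alpha(\nu(y))\ge-c\ \text{ for all }\alpha\in\Delta\}.$$
Fix a place $w$ and a uniformizer $\pi_w$, and put $A^0=\{\lambda(\pi_w):\lambda\in X_*(A)\}\subset A(F_w)$. The following facts are recalled in the appendix.

**(1.2.1)** *There is $c_0$ such that $\mathfrak S=\mathfrak S(c_0)$ meets every $G(F)$-orbit.*

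**(1.2.2)** *For every $c$ there is a compact set $\Omega\subset\mathcal Y$ such that $\mathfrak S(c)\subset P_0(F)A^0\Omega$.*

**(1.2.3)** *For every $c$ there is $C$ such that, for $y\in\mathfrak S(c)$ and $\gamma\in G(F)-P_\alpha(F)$,*
$$\varpi_\alpha(\nu(\gamma y))\le\varpi_\alpha(\nu(y))-\alpha(\nu(y))+C .$$

The *height* is the $G(F)$-invariant function
$$h(y)=\sup\{\|\nu(\gamma y)\|:\ \gamma\in G(F),\ \gamma y\in\mathfrak S\}.$$

**1.3 Lemma.** *a) The function $h^2-\|\nu\|^2$ is bounded on each $\mathfrak S(c)$.*

*b) For every $\rho$ there is $h_\rho$ with the following property. If $y\in\mathfrak S$ and $h(y)\ge h_\rho$, then there is $\xi\in\Xi$ such that*
$$|h(y')-h(y)-\xi(\nu(y')-\nu(y))|\le1$$
*for all $y'$ at distance at most $\rho$ from $y$.*

Proof. a) We may assume $c\ge c_0$. Let $y$ and $\gamma y$ lie in $\mathfrak S(c)$, and put $\delta=\nu(\gamma y)-\nu(y)$. If $\gamma\in P_\alpha(F)$, then $\varpi_\alpha(\delta)=0$ by (2) and the product formula. Otherwise (1.2.3), applied to $\gamma$ and to $\gamma^{-1}$, gives
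$$-C-c\le\varpi_\alpha(\delta)\le C-\alpha(\nu(y))\le C+c .$$
In this case both $\varpi_\alpha(\delta)$ and $\alpha(\nu(y))$ are bounded. Hence $\delta$ is bounded, and so is $\langle\nu(y),\delta\rangle$ by (1). It follows that $\|\nu(\gamma y)\|^2-\|\nu(y)\|^2$ is bounded.

b) The points $y'$ lie in a fixed set $\mathfrak S(c)$. By a), as $h(y)\to\infty$ we have, uniformly,
$$h(y')-h(y)=\|\nu(y')\|-\|\nu(y)\|+o(1)=\Big\langle\frac{\nu(y)}{\|\nu(y)\|},\,\nu(y')-\nu(y)\Big\rangle+o(1).$$
By (1) and the inequalities $\alpha(\nu(y))\ge-c_0$, the distance from the linear form $\langle\nu(y),\cdot\,\rangle/\|\nu(y)\|$ to $\Xi$ tends to $0$. ∎

By a) and (1.2.2), a set on which $h$ is bounded is contained in the $G(F)$-translates of a compact set. By a), $h$ is also bounded on any bounded neighbourhood of such a set.

### The Hecke operators and their resolution

Let $v\in S$. The torus $A_v$ contains a $P_0(F_v)$-conjugate of $A$. Let $a_{v,\alpha}\in A_v(F_v)$ be the corresponding conjugate of $\lambda_\alpha(\pi_v^{-1})$.

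**1.4 Lemma.** *Let $T_{v,\alpha}\in\mathcal H_v$ be the operator*
$$go_v\mapsto\sum_{x\in K_va_{v,\alpha}o_v}gx$$
*on $\mathbf Z[Y_v]$. Suppose that $\varpi_\alpha$ has a positive coefficient in $\xi\in\Xi$. Then there is $\varepsilon>0$ such that, for every $y\in Y_v$, there is $z\in Y_v$ with*
$$T_{v,\alpha}z=y+\sum_j y_j,$$
*where $\xi\circ\nu$ is at most $\xi(\nu(y))-\varepsilon$ at $z$ and at every $y_j$.*

Proof. Write $a=a_{v,\alpha}$ and $o=o_v$. The vector $ao$ is dominant. Let $x\in K_vao$, and let $\bar x$ be its retraction. By [Bruhat–Tits, 4.4.4], $ao-\bar x$ is a nonnegative combination of the simple coroots of $B_v$, and it vanishes only if $x=ao$. Thus $\varpi_\beta(\bar x)\le\varpi_\beta(ao)$ for all $\beta\in\Delta$.

Suppose that equality holds for $\beta=\alpha$. Then only coroots of the Levi factor of $P_\alpha$ occur, so $ao-\bar x$ is orthogonal to $ao$. The retraction does not increase distances, so $\|\bar x\|\le\|ao\|$. This forces $\bar x=ao$.

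Hence $\xi(\nu(x))<\xi(\nu(ao))$ for each of the finitely many $x\ne ao$. Also $\xi(\nu(o))<\xi(\nu(ao))$. Now write $y=bao$ with $b\in B_v(F_v)$, take $z=bo$, and apply (2). ∎

**1.5 The complex.** Let $\Lambda=\mathbf Z[t_{v,\alpha}:v\in S,\ \alpha\in\Delta]$ be a polynomial ring. Let $D_v$ be the Koszul complex of the commuting operators $T_{v,\alpha}-t_{v,\alpha}$, $\alpha\in\Delta$, on
$$\mathbf Z[t_{v,\alpha}:\alpha\in\Delta]\otimes\mathbf Z[Y_v].$$
These operators form a regular sequence. So $D_v$ resolves $\mathbf Z[Y_v]$, on which $t_{v,\alpha}$ acts as $T_{v,\alpha}$.

Let $D_\Sigma$ be the chain complex of the barycentric subdivision of $\mathcal B$, which resolves $\mathbf Z$. Let $W$ be a free resolution of $\mathbf Z$ over $\mathbf Z[G(F)]$. Put
$$D=D_\Sigma\otimes\bigotimes_{v\in S}D_v\otimes\mathbf Z[Y'],\qquad E=W\otimes D .$$
As modules over $R\otimes\Lambda$,
$$H_i(K,M)=H_i\big((E\otimes M)_{G(F)}\big).\tag{3}$$

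The complexes $D$ and $E$ have natural $\Lambda$-bases, which $G(F)$ permutes. It acts freely on the basis of $E$. Each basis element has a *position* in $\mathcal Y$: take the barycentre of its simplex together with its components in the $Y_v$ and in $Y'$.

For a function $f$ on $\mathcal Y$ and a chain $c$, let $f(c)$ be the maximum of $f$ on the positions of the basis elements occurring in $c$. Put $f(0)=-\infty$. We say that a $\Lambda$-linear map

- has *range at most $\rho$* if it sends each basis element to a combination of basis elements at distance at most $\rho$ from it;
- *lowers $f$ by $m$ in degree $j$* if it sends each basis element $e$ of degree $j$ to a chain $c$ with $f(c)\le f(e)-m$.

The same terms apply to each tensor factor. The differential $d$ has finite range.

**1.6 Proposition.** *There is $\rho_0$ with the following property. For each $\xi\in\Xi$ there is a $\Lambda$-linear map $s_\xi:E\to E$ of degree $1$ such that*

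- *the maps $d$, $s_\xi$ and $\phi_\xi=1-ds_\xi-s_\xi d$ have range at most $\rho_0$;*
- *the map $\phi_\xi$ lowers $\xi\circ\nu$ by $1$ in all degrees $<n$.*

No equivariance is required here.

Proof. Fix $\xi$ and put $f=\xi\circ\nu$. We treat the factors separately and then take their product.

a) *On $D_\Sigma$ there is $s$ of finite range such that $\phi=1-ds-sd$ lowers $f$ by $1$ in degrees $<k$.*

We may assume $k\ge1$. Up to a scalar, $f$ is a Busemann function on $\mathcal B$ that is nonconstant on every irreducible factor. For such a function on a thick Euclidean building of dimension $k$, the horospheres are $(k-2)$-connected [Bux–Wortman 2]. The same holds for the sets $\{f\le t\}$, which deformation retract onto them.

Let $\delta$ bound the variation of $f$ on a simplex. It follows that a reduced simplicial cycle $c$ of degree at most $k-2$ bounds a chain $c'$ with $f(c')\le f(c)+2\delta$.

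Send each vertex $e$ to a vertex $\phi e$ with $f(\phi e)\le f(e)-3k\delta-1$. For a simplex $e$ of dimension $1,\dots,k-1$, let $\phi e$ be a filling of $\phi\,de$ as above. At most $3\delta$ is lost in each degree, so $\phi$ lowers $f$ by $1$ in degrees $<k$. Since $\mathcal B$ is contractible, we can then choose $se$ in degrees $<k$ so that
$$d\,se=e-\phi e-s\,de .$$
Put $s=0$ in degree $k$.

These choices can be made with finite range and bounded coefficients. Indeed, the group $\prod_{v\in\Sigma}P_0(F_v)$ has finitely many orbits of simplices, and it changes $f$ only by constants. By induction and local finiteness, each step involves only finitely many orbits of pairs (simplex, cycle to be filled). Make one choice for each orbit and translate it.

b) *On $D_v$ there is $s$ of finite range such that $\phi=1-ds-sd$ lowers $f$ by some $\varepsilon>0$ in degree $0$.*

Choose $\alpha$ as in 1.4. Send $y\in Y_v$ to $z\otimes e_\alpha$, where $z$ is given by 1.4 and $e_\alpha$ is the Koszul generator. Put $s=0$ in the other degrees. Then
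$$\phi y=y-T_{v,\alpha}z+t_{v,\alpha}z=t_{v,\alpha}z-\sum_jy_j .$$

c) *The product.* Call *low* the degrees $<k$ of $D_\Sigma$ and the degree $0$ of $D_v$. On each of these factors, put
$$s^{(N)}=s(1+\phi+\dots+\phi^{N-1})$$
in low degrees, and $s^{(N)}=0$ in the others. Put $\phi^{(N)}=1-ds^{(N)}-s^{(N)}d$.

In low degrees $\phi^{(N)}=\phi^N$, so it lowers $f$ by an amount tending to infinity with $N$. In all degrees, $s^{(N)}$ raises $f$ by at most a constant independent of $N$. The same is then true of $\phi^{(N)}$.

Let $\phi_\xi$ be the tensor product of the maps $\phi^{(N)}$ with the identities of $W$ and $\mathbf Z[Y']$. It is homotopic to $1$ by a homotopy $s_\xi$ of finite range. A basis element of $E$ of degree $<k+|S|$ has at least one factor of low degree. So for large $N$, the map $\phi_\xi$ lowers $f$ by $2$ in degrees $<n$.

d) *Uniformity.* As $\phi_\xi$ has finite range, it lowers $\xi'\circ\nu$ by $1$ in these degrees for all $\xi'$ near $\xi$. Since $\Xi$ is compact, finitely many of the maps $s_\xi$ suffice. ∎

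**1.7 Fundamental lemma.** *There is a $\Lambda[G(F)]$-linear map $s:E\to E$, of degree $1$ and of finite range, such that $\phi=1-ds-sd$ satisfies*
$$h(\phi e)\le h(e)-1$$
*for all basis elements $e$ of degree $<n$ and of sufficiently large height.*

Proof. Put $m_j=1+(n-1-j)(2\rho_0+3)$. We define $s$ in degrees $j=0,\dots,n-1$ by induction, so that $h(\phi e)\le h(e)-m_j$ for $e$ of degree $j$ and large height. We put $s=0$ in higher degrees.

It suffices to define $se$ for one basis element $e$ in each orbit, with uniform bounds. We choose $e$ with position $y\in\mathfrak S$. Put $c=e-s\,de$. Then
$$dc=\phi(de).$$
By induction, $c$, $de$ and $dc$ lie within a distance $\rho$ of $y$ that does not depend on $e$. Fix an integer $N\ge\rho+m_j+1$, and put $\rho'=\rho+N\rho_0$.

If $h(y)<h_{\rho'}$, put $se=0$. Otherwise take $\xi$ from 1.3 b) for the radius $\rho'$, and put
$$u=s_\xi(1+\phi_\xi+\dots+\phi_\xi^{N-1}),\qquad se=uc .$$
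This gives a map of range at most $\rho'$. Since $du+ud=1-\phi_\xi^N$, we have
$$\phi e=c-duc=\phi_\xi^Nc+u\,dc .$$

We estimate the two terms using $f=\xi\circ\nu-\xi(\nu(y))$. On the ball of radius $\rho'$ about $y$, this function differs from $h-h(y)$ by at most $1$. For the first term,
$$f(\phi_\xi^Nc)\le\rho-N\le-m_j-1 .$$
The second term vanishes if $j=0$. If $j>0$, the basis elements in $de$ have height within $\rho_0+1$ of $h(y)$. For large $h(y)$ the induction hypothesis applies to them, and gives
$$h(dc)\le h(y)+\rho_0+1-m_{j-1}.$$
Hence $f(dc)\le\rho_0+2-m_{j-1}$. In degree $j-1$ the map $u$ raises $f$ by at most $\rho_0$, so
$$f(u\,dc)\le2\rho_0+2-m_{j-1}=-m_j-1 .$$
Both terms lie in the ball of radius $\rho'$. Therefore $h(\phi e)\le h(y)-m_j$. ∎

**1.8 Proof of Theorem 1.** By 1.7 and the remark after 1.3, there is $h_1$ such that
$$h(\phi c)\le\max(h(c)-1,\,h_1)$$
for all chains $c$ of degree $<n$. So each such chain is sent to height at most $h_1$ by a power of $\phi$.

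The complex $D$ is bounded and $d$ has finite range. By descending induction on $j$, we can therefore choose numbers $b_j\ge h_1$ such that the spans
$$D'_j=\sum_{\deg e=j,\ h(e)\le b_j}\Lambda e$$
form a subcomplex $D'$ of $D$. Each $D'_j$ is a direct summand of $D_j$. Its basis consists of finitely many $G(F)$-orbits, with finite stabilizers.

For a finite subgroup $\Gamma$ of $G(F)$, the module $H_l(\Gamma,\Lambda\otimes M)=\Lambda\otimes H_l(\Gamma,M)$ is finitely generated over the noetherian ring $R\otimes\Lambda$. By Shapiro's lemma and the hyperhomology spectral sequence, each homology group of
$$(W\otimes D'\otimes M)_{G(F)}$$
is then finitely generated over $R\otimes\Lambda$.

This is a subcomplex of $(E\otimes M)_{G(F)}$. Since $s$ is equivariant, $\phi$ acts on the latter complex and is homotopic to the identity. So every cycle of degree $i<n$ is homologous to a cycle of the subcomplex. By (3), $H_i(K,M)$ is a quotient of a finitely generated $R\otimes\Lambda$-module. ∎

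## Chapter 2. The Hecke algebra and its eigenclasses

We prove Theorem 2. Fix $S$ with $i<k+|S|$.

**2.1 Finite generation.** The algebra $\mathbf T_i(M)$ is commutative and contains the image of $R\otimes\Lambda$. It is therefore an $R\otimes\Lambda$-submodule of $\operatorname{End}_{R\otimes\Lambda}H_i(K,M)$. By Theorem 1 it is finite over $R\otimes\Lambda$. This proves (i).

In particular, a system of Hecke eigenvalues occurring in degree $i$ is determined by its values at a fixed finite set of places.

**2.2 Multiplicities.** Suppose that $H_i(K,L)$ has $g$ generators over $L\otimes\mathcal H_S$. A linear form with given eigenvalues is determined by its values on these generators. Each eigenspace thus has dimension at most $g$. This proves (ii).

**2.3 Separation.** Put $H=H_i(K,L)$. For a maximal ideal $\mathfrak m$ of $\mathbf T_i(L)$, every linear form on $H/\mathfrak m^NH$ is a generalized eigenclass. An element killed by all these forms, for all $\mathfrak m$ and $N$, vanishes in every localization $H_{\mathfrak m}$ by Krull's intersection theorem. It is therefore zero. This proves (iii).

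## Chapter 3. The case of split groups

Now $G$ is a Chevalley group, $\Sigma=\emptyset$ and $\mathbf K=\prod_vG(O_v)$. The group $K$ is the kernel of reduction of $\mathbf K$ modulo an effective divisor $\mathfrak n\ne0$. The good places are those outside $\mathfrak n$.

Write $P_0=B=AU$ and $\mathcal Y=G(\mathbf A)/K$, and take $\nu=\nu_0$. Let $\Gamma_y$ be the stabilizer of $y$ in $G(F)$. Put
$$\deg y=\sum_{\beta\in\Delta}\varpi_\beta(\nu(y))\in\mathbf Z .$$

Fix $y$. By (1.2.1), (2) and (1.2.3), each $\varpi_\beta(\nu(\gamma y))$ is bounded above as $\gamma$ varies in $G(F)$. A condition $\deg\gamma y\ge m$ therefore bounds $\nu(\gamma y)$. By (1.2.2) and the finiteness of $\Gamma_y$, it holds for only finitely many cosets $B(F)\gamma$.

Call $y$ *deep* if all the $\beta(\nu(y))$ are positive and exceed the constant of (1.2.3) for $c=0$. Then $\deg\gamma y<\deg y$ for all $\gamma\notin B(F)$.

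**3.1 Eisenstein classes.** Let $L\supset\mathbf F_q$ be an uncountable algebraically closed field. An $\mathbf F_q$-embedding $\sigma$ of the function field of $X^i$ into $L$ gives $i$ distinct embeddings $\sigma_1,\dots,\sigma_i$ of $F$.

Fix a simple root $\alpha$, with root subgroup $u_\alpha:\mathbf G_a\to U$. Let $x_\alpha:U\to\mathbf G_a$ be the corresponding coordinate, which is a homomorphism. Define a character $\chi_\sigma$ of $B(F)$ by
$$\chi_\sigma(ua)=\prod_j\sigma_j(\alpha(a)).$$
Each map $ua\mapsto\sigma_j(x_\alpha(u))$ is a $1$-cocycle with values in $L(\sigma_j\circ\alpha)$. Let
$$c_\sigma\in H^i(B(F),L(\chi_\sigma))$$
be the cup product of these cocycles.

Put $K_A=A(\mathbf A)\cap K$. We have $A(F)\cap K_A=1$, and $L^\times$ is divisible. So $\chi_\sigma^{-1}$ extends to a character $\psi:A(\mathbf A)/K_A\to L^\times$, which we view as a character of $B(\mathbf A)$. Let $z$ be an indeterminate. An operator $T\in\mathcal H_v$ has the form $gK\mapsto\sum_ln_l\,gb_lK$ with $b_l\in B(F_v)$, and we put
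$$\theta_\psi(T)=\sum_ln_l\,\psi(b_l)\,z^{-\deg b_l}.$$

**3.2 Proposition.** *There is an additive map $\mathcal E_{\sigma,\psi}:H_i(K,\mathbf Z)\to L((z))$ with the following properties.*

*a) For every good $v$ and every $T\in\mathcal H_v$, we have $\mathcal E_{\sigma,\psi}\circ T=\theta_\psi(T)\,\mathcal E_{\sigma,\psi}$.*

*b) Let $y=aK$ be deep, with $a\in A(\mathbf A)$. Let $x_1,\dots,x_i\in F$ satisfy $u_\alpha(x_l)\in\Gamma_y$. Let $\eta\in H_i(\Gamma_y,\mathbf Z)$ be the image of the fundamental class under the resulting map $\mathbf Z^i\to\Gamma_y$. Then*
$$\mathcal E_{\sigma,\psi}(\eta)\in z^{-\deg y}\big(\pm\psi(a)\det(\sigma_j(x_l))+zL[[z]]\big).$$

*c) Maps $\mathcal E_{\sigma,\psi}$ with pairwise different sets $\{\sigma_1,\dots,\sigma_i\}$ are linearly independent over $L((z))$. In particular each of them is nonzero.*

Proof. Let $\mathcal Y_m$ be the set of points of degree $m$. The $G(F)$-module induced from the $B(F)$-module $\mathbf Z[\mathcal Y_m]$ has as a basis the pairs $(B(F)\gamma,y)$ with $\deg\gamma y=m$. Send $y$ to the finite sum of all such pairs. This map is equivariant, so Shapiro's lemma gives a constant term
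$$\mathrm{CT}_m:H_i(K,\mathbf Z)\to H_i(B(F),\mathbf Z[\mathcal Y_m]).$$
On a given class it vanishes for large $m$.

Define $f:\mathcal Y\to L$ by $f(bK)=\psi(b)$ for $b\in B(\mathbf A)$, and by $f=0$ outside $B(\mathbf A)K$. This is a $B(F)$-map $\mathbf Z[\mathcal Y]\to L(\chi_\sigma^{-1})$. Put
$$\mathcal E_{\sigma,\psi}(\eta)=\sum_mz^{-m}\,\langle c_\sigma,\ f_*\mathrm{CT}_m\eta\rangle .$$

a) Write $T=\sum_lT^{(l)}$, where $T^{(l)}$ changes the degree by $l$. Each $T^{(l)}$ commutes with $B(F)$. We have
$$\mathrm{CT}_m\,T=\sum_lT^{(l)}\,\mathrm{CT}_{m-l},$$
as this already holds for the permutation modules. Moreover $\sum_lz^{-l}f\circ T^{(l)}=\theta_\psi(T)f$. These two identities give a).

b) As $y$ is deep, the largest degree in its orbit is $\deg y$, and only the coset $B(F)$ attains it. Its contribution is $\psi(a)\langle c_\sigma,\eta\rangle$. On the fundamental class of $\mathbf Z^i$, a cup product of $i$ homomorphisms takes the value of their determinant, up to a fixed sign.

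c) Take $g$ such maps. Distinct field embeddings are linearly independent, so the $g$ alternating forms $\det(\sigma_j(x_l))$ on $F^i$ are linearly independent. Choose $g$ tuples on which their matrix of values is invertible. Then choose a deep point $y=aK$ whose stabilizer contains all the elements $u_\alpha(x_l)$ involved. For $a$ one can take the value of a strictly dominant cocharacter at an idele with sufficiently large poles.

By b), the values of the $g$ maps on the $g$ corresponding classes form a matrix with invertible leading coefficient. ∎

**3.3 Proof of Theorem 3.** Theorem 1 gives one implication. For the other, suppose that $1\le|S|\le i$. The case $S=\emptyset$ will follow from Theorem 4.

The group of $S$-units of $F$ modulo $\mathbf F_q^\times$ is free of rank $|S|-1$. Consider the functions $\prod_j\mathrm{pr}_j^*u$ on $X^i$, where $u$ runs over the $S$-units. They generate over $\mathbf F_q$ a field $\mathcal F_0$ of transcendence degree less than $i$. Some element of some $\mathrm{pr}_j^*F$ is therefore transcendental over $\mathcal F_0$. Consequently a given $\mathbf F_q$-embedding $\mathcal F_0\to L$ has extensions $\sigma$ with infinitely many different sets $\{\sigma_1,\dots,\sigma_i\}$.

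Put $A_S=\prod_{v\in S}A(F_v)$. For two such extensions $\sigma$ and $\sigma'$, the character $\chi_\sigma/\chi_{\sigma'}$ is trivial on $A(F)\cap A_SK_A$, because $\alpha$ maps this group to $S$-units. It therefore extends to a character of $A(\mathbf A)/A_SK_A$. So we may choose all the characters $\psi$ with the same restriction to $A_S$.

The eigenvalues $\theta_\psi$ then agree on $\mathcal H_S$. By 3.2, the module $\operatorname{Hom}(H_i(K,\mathbf Z),L((z)))$ has an $\mathcal H_S$-eigenspace of infinite dimension over $L((z))$. This is impossible if $H_i(K,\mathbf Z)$ is finitely generated over $\mathcal H_S$. ∎

**3.4 Proof of Theorem 4.** Write $H=H_i(K,\mathbf Z)$ and $\mathbf T=\mathbf T_i(\mathbf Z)$, and fix $S$ with $|S|=i+1$.

*The upper bound.* The $\mathbf T$-module $H$ is faithful and finitely generated, and $\mathbf T$ is finite over $\Lambda$. So $\dim\mathbf T/p$ is the dimension of the $\Lambda/p$-module $H/pH$.

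Let $H_{\le m}$ be the sum of the $H_i(\Gamma_y,\mathbf Z)$ over the orbits all of whose points have degree at most $m$. Each $T_{v,\beta}$ changes degrees by a bounded amount. The polynomials of degree at most $m$ thus send a fixed finite set of generators into $H_{\le O(m)}$. By the theory of the Hilbert polynomial, it is enough to prove that
$$\dim_{\mathbf F_p}H_{\le m}/p=O(m^{r+i}).$$

Each of the orbits concerned has a point $y\in\mathfrak S$, and there $\|\nu(y)\|=O(m)$. By (1.2.2) we may take $y\in a\Omega$, where $\Omega$ is now finite, $a\in A^0$ and $\|\nu_0(a)\|=O(m)$. So there are $O(m^r)$ orbits.

In a faithful representation of $G$, the entries of the elements of $\Gamma_y$ have poles bounded by a fixed divisor plus $O(m)\,w$. Hence $\log|\Gamma_y|=O(m)$. For any finite group $\Gamma$,
$$\dim H_i(\Gamma,\mathbf Z)/p\le\dim H_i(\Gamma,\mathbf F_p)\le(1+\log_p|\Gamma|)^i .$$
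To see this, pass to a Sylow $p$-subgroup, of order $p^e$ say. The Hochschild–Serre spectral sequences of a central series bound its Poincaré series by $(1-t)^{-e}$, coefficient by coefficient. The required estimate follows.

*The lower bound.* Choose $\sigma$ and an extension $\psi_0$ of $\chi_\sigma^{-1}$. Their values lie in a countable subfield $L_0$ of $L$. Let $\mu:X_*(A)\to L^\times$ be a character whose values on a basis are algebraically independent over $L_0$. Put
$$\psi=\psi_0\cdot(\mu\circ\nu_0),\qquad\tilde\psi=\psi\,z^{-\deg}.$$
By 3.2, $\theta_\psi$ defines a homomorphism $\mathbf T/p\to L(z)$. Let $\mathcal K$ be the fraction field of its image. Since $\mathbf T/p$ is finitely generated, it suffices to show that $\mathcal K$ has transcendence degree at least $r+i$.

Let $v$ be good. The character $\tilde\psi$ embeds the Laurent polynomial ring $\mathbf F_p[A(F_v)/A(O_v)]$, in $r$ variables, into $L(z)$. By 1.4, the Laurent polynomial corresponding to $\theta_\psi(T_{v,\beta})$ has $a_{v,\beta}$ as its only monomial of largest degree. These $r$ monomials are multiplicatively independent, so the $r$ Laurent polynomials are algebraically independent. Hence $\tilde\psi(A(F_v))$ is algebraic over $\mathcal K$, for every good $v$.

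Let $x\in F^\times$ be congruent to $1$ modulo $\mathfrak n$. Evaluating $\tilde\psi$ at $\alpha^\vee(x)$ shows that $\prod_j\sigma_j(x)$ is algebraic over $\mathcal K$.

Choose a nonconstant $u\in F$ congruent to $0$ modulo $\mathfrak n$. Choose pairwise coprime polynomials $Q_0,\dots,Q_i$ over $\mathbf F_q$, of the same positive degree and with constant term $1$. After homogenization, the $i+1$ polynomials $\prod_jQ_l(X_j)$ have no common zero on $(\mathbf P^1)^i$. They are sections of an ample line bundle, so they define a finite morphism to $\mathbf P^i$. The elements $\sigma_j(u)$ are algebraically independent. Hence the elements $\prod_j\sigma_j(Q_l(u))$ generate a subfield of $L_0$ of transcendence degree $i$, and they are algebraic over $\mathcal K$.

For any one good $v$, the group $\tilde\psi(A(F_v))$ supplies $r$ further elements that are algebraic over $\mathcal K$ and algebraically independent over $L_0$. So $\mathcal K$ has transcendence degree at least $r+i$. ∎

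## Appendix

We deduce 1.2 from two theorems of reduction theory [Harder 1], [Springer]:

- there is $c$ such that every coset $G(F)g$ in $G(\mathbf A)$ contains an element $g'$ with $\alpha(\nu_0(g'))\ge-c$ for all $\alpha\in\Delta$;
- $P_0(F)$ is cocompact in the kernel of $\nu_0:P_0(\mathbf A)\to\mathfrak a$.

**(Ap.1)** By (2), the difference $\nu(gy_1)-\nu_0(g)$ is bounded for $g\in G(\mathbf A)$ and $y_1$ in a compact subset of $\mathcal Y$. The first theorem then gives (1.2.1).

**(Ap.2)** Write $y\in\mathfrak S(c)$ as $by_1$, with $b\in P_0(\mathbf A)$ and $y_1$ in a fixed compact set. The lattice $\nu_0(A^0)$ has finite index in $\nu_0(P_0(\mathbf A))$. By the second theorem, $b=\gamma\omega a$, with $\gamma\in P_0(F)$, $a\in A^0$, and $\omega$ in a fixed compact subset of $P_0(\mathbf A)$.

The numbers $|\alpha(a)|$ are bounded below in terms of $c$. So $a^{-1}\omega a$ stays in a compact set. Since $y=\gamma a\,(a^{-1}\omega a)y_1$, this gives (1.2.2).

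**(Ap.3)** Let $e$ span the line $\det\operatorname{Lie}U_\alpha$ in the exterior algebra of $\operatorname{Lie}G$, and let $V$ be the $G$-module that it generates. By the density of the big cell, $V$ is the direct sum of $Fe$ and of weight spaces for $A$ of weights $\varpi_\alpha-\mu$, where $\mu$ is a nonempty sum of roots of $U_\alpha$. The stabilizer of $Fe$ in $G(F)$ is a proper subgroup containing $P_\alpha(F)$, so it equals $P_\alpha(F)$.

Let $\|\cdot\|$ be the adelic height defined by a basis of weight vectors. For $g\in G(\mathbf A)$,
$$\log_q\|g^{-1}e\|=-\varpi_\alpha(\nu_0(g))+O(1).$$

To prove (1.2.3), we may assume by (1.2.2) that $y\in a\Omega$ with $a\in A^0$. If $\gamma\notin P_\alpha(F)$, the vector $\gamma^{-1}e$ has a nonzero coordinate of some weight $\varpi_\alpha-\mu$ as above. The product formula gives
$$-\varpi_\alpha(\nu(\gamma y))=\log_q\|a^{-1}\gamma^{-1}e\|+O(1)\ge-\varpi_\alpha(\nu(y))+\mu(\nu(y))+O(1).$$
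There are finitely many possible $\mu$, and each $\mu-\alpha$ is a nonnegative combination of simple roots. So $\mu(\nu(y))\ge\alpha(\nu(y))-O(1)$ on $\mathfrak S(c)$. This gives (1.2.3).
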